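\documentclass[11pt,leqno]{article}
\usepackage[a4paper,total={6in,8.6in}]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,titlesec,hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\titleformat{\section}{\normalfont\bfseries}{\thesection}{1em}{}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{1em}{}

\newcommand{\kk}{\Bbbk}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
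\newcommand{\hc}{\mathfrak{hc}}
\newcommand{\ch}{\mathfrak{ch}}
\newcommand{\Mel}{\mathfrak{M}}
\newcommand{\Four}{\mathsf{F}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\RHom}{\operatorname{RHom}}

\begin{document}
\title{On a t-exact Mellin transform for reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the composition of the Harish-Chandra and Radon transforms becomes t-exact on all constructible sheaves on a reductive group once the Mellin transform along the torus is inserted between them. No equivariance or monodromy condition is needed, and the coefficient field may have any characteristic. The theorem contains both the exactness theorem of Gabber and Loeser for tori and the exactness known for character sheaves. We deduce that the Harish-Chandra transform followed by the Kazhdan--Laumon Fourier transform is t-exact on all $\ell$-adic sheaves. We also attach to every simple perverse sheaf on a complex reductive group a Weyl group orbit of translated subtori of the dual torus.
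\end{abstract}

\section{Introduction}

\subsection{Notation.}
We work in one of two settings.
\begin{itemize}
\item[(B)] Complex varieties and algebraically constructible sheaves in the analytic topology. The coefficient field $\kk$ is algebraically closed, of any characteristic.
\item[(E)] Varieties over an algebraically closed field of characteristic different from $\ell$, and constructible \'etale sheaves with $\kk=\overline{\mathbb Q}_\ell$ or $\overline{\mathbb F}_\ell$.
\end{itemize}
The bounded constructible derived category of $X$ is $D(X)$. The symbols $D^{\le0}$, $D^{\ge0}$ and $H^i$ refer to its perverse t-structure. If $f$ is smooth of relative dimension $d$, we call $f^*[d]$ the \emph{normalized pullback}. Restrictions are $*$-restrictions unless stated otherwise. Local systems on tori are assumed tame, and Tate twists are ignored.

We often write complexes as functions. Thus $\F(f(x))$ means $f^*\F$, and $\int^*_{a\in A}$, $\int^!_{a\in A}$ are the two pushforwards along a factor $A$.

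\subsection{Background and the main results.}\label{ss:intro}
Let $G$ be a connected reductive group with opposite Borel subgroups $B=TU$, $B^-=TU^-$ and Weyl group $W$. Put $N=\dim U$, $r=\dim T$ and
\[
Y=(G/U\times G/U)/T,\qquad Y^-=(G/U^-\times G/U)/T .
\]
The Harish-Chandra transforms are $\hc_*=q_*p^*[N]$ and $\hc_!=q_!p^*[N]$, where
\[
G\xleftarrow{\ p\ }G\times G/B\xrightarrow{\ q\ }Y,\qquad p(g,yB)=g,\quad q(g,yB)=(gyU,yU).
\]
The Radon transform $R_!\colon D(Y)\to D(Y^-)$, and the convolution $M_\cL\colon D(Y)\to D(Y)$ with a local system $\cL$ on $T$, are given by
\[
R_!\cG(x,y)=\int^!_{u\in U^-}\cG(xu,y)[N],\qquad
M_\cL\cG(x,y)=\int^*_{t\in T}\cG(xt,y)\otimes\cL(t)[r].
\]

The functor $R_!\circ\hc_*$ is t-exact on character sheaves. This was proved for $D$-modules in \cite{BFO}, for unipotent monodromy in \cite{CYD}, and for monodromy of finite order and any coefficient field by Gonin, Ionov and Tolmachov \cite{GIT}, who state the Verdier dual form. Bezrukavnikov and Yom Din \cite[\S\S1.2--1.3]{BYD} raised two problems about what lies beyond character sheaves. They conjectured that $R_!\circ\hc_*$ is t-exact on all conjugation-equivariant sheaves. They also asked for a ``Mellin transform for reductive groups'', extending the t-exact conservative functor that Gabber and Loeser \cite{GL} constructed for tori. We construct such a transform and deduce a normalized form of the conjecture. Neither result needs equivariance.

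In setting (B), let $\Lambda=\kk[\pi_1(T)]$, so that $T^\vee=\operatorname{Spec}\Lambda$ is the torus of rank one local systems on $T$. Let $\cL_\Lambda$ be the universal local system. Let $D(X,\Lambda)$ be the constructible derived category with coefficients in $\Lambda$, with its usual perverse t-structure \cite{Ach}.

\begin{theorem}[Corollary \ref{cor:universal}]\label{thm:A}
In setting \textup{(B)}, the functor
\[
\Mel=R_!\circ M_{\cL_\Lambda}\circ\hc_*\colon D(G)\to D(Y^-,\Lambda)
\]
is t-exact and conservative.
\end{theorem}

For $G=T$ this is the theorem of Gabber and Loeser. For $G=\mathrm{GL}_n$, the functor $\Mel$ is the sheaf version of integrating a function of $g$ against $\prod_i d_i(x^{-1}gy)^{s_i}$, where the $d_i$ are the leading principal minors. We derive Theorem \ref{thm:A} from a statement about the formal neighborhood of each point of $T^\vee$, Theorem \ref{thm:main}, which holds in both settings. That statement also implies the exactness on character sheaves (Corollary \ref{cor:monodromic}).

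In positive characteristic the Radon transform has a normalized version, the Fourier transform $\Four$ on $G/U$ of Kazhdan and Laumon \cite{KL}. It gives a statement with ordinary coefficients.

\begin{theorem}[Theorem \ref{thm:fourier}]\label{thm:B}
In setting \textup{(E)} and positive characteristic, the functors $\Four_*\circ\hc_*$ and $\Four_!\circ\hc_!$ are t-exact and conservative on $D(G)$.
\end{theorem}

The support of $\Mel(\F)$ in $T^\vee$ serves as an infinitesimal character of $\F$.

\begin{theorem}[Theorem \ref{thm:support} and Remark \ref{rem:equivariant}]\label{thm:C}
In setting \textup{(B)}, let $\F$ be a simple perverse sheaf on $G$. The support of $\Mel(\F)$ in $T^\vee$ is the $W$-orbit of one translated subtorus. If $\F$ is conjugation-equivariant, this support is finite exactly when $\F$ is a character sheaf.
\end{theorem}

Right exactness in Theorem \ref{thm:A} is Artin vanishing. For left exactness we pass to a toroidal compactification of $G$ and cut it into affine pieces that move with the point of $Y^-$. Radon transforms carry each piece to an open one, and there the problem becomes a local Mellin transform along the center of a Levi subgroup. The proof allows parameters, so the results apply to sheaves on any $G$-variety. Spherical varieties are treated in Subsection \ref{ss:spherical}.

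\subsection{Relation to other works.}
The proofs in \cite{CYD,GIT} identify the functor with nearby cycles along the Vinberg degeneration. That identification cannot hold for all sheaves, since those nearby cycles kill skyscrapers. Our Proposition \ref{prop:stratum} is modeled on the filtration of nearby cycles in \cite[\S4.1]{GIT}. The use of Artin vanishing in both directions goes back to Beilinson's basic lemma \cite{Bei1}. The closest exactness results that we know beyond character sheaves are those for parabolic restriction \cite{BYD} and for Whittaker averaging \cite{BBM}.

For tori and arbitrary coefficient fields, see \cite{LMW1}. The ``non-abelian Mellin transformations'' of \cite{LMW2} are defined by universal covers and are a different construction. The argument of \cite{BFO} rests on the exactness of global sections of $D$-modules on $G$. It suggests Theorem \ref{thm:A}, and we expect that it can give another proof for complex coefficients. It is not available for modular or $\ell$-adic sheaves.

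Without the Mellin transform or the Fourier normalization, exactness on $D(G)$ fails (Remark \ref{rem:failure}). We make no claim about the conjecture of \cite{BYD} in its literal form. We also do not extend the compatibility with Verdier duality proved in \cite{GIT,GRV}.

\section{Setup and the statement of the main results}

\subsection{Towers.}
A \emph{tower} is an inverse system $\cG_\bullet=(\cG_n)_{n\ge1}$ in $D(X)$ whose cohomological range is bounded independently of $n$. An inverse system in an abelian category is \emph{null} if for every $n$ some transition map to level $n$ vanishes. We write $\cG_\bullet\ge0$ if $H^i(\cG_\bullet)$ is null for all $i<0$. We call $\cG_\bullet$ \emph{perverse} if $H^i(\cG_\bullet)$ is null for all $i\ne0$.

Null systems are closed under subquotients and extensions. So the condition $\ge0$ passes to extensions, direct summands and pro-isomorphic towers. It is preserved by left t-exact functors of finite amplitude, and it can be checked after normalized pullback along a smooth surjection. If a doubly indexed system is null in one index for each value of the other, then its diagonal is null.

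Fix a (topological) generator of the (tame) fundamental group of $\Gm$. Let $\cJ_n$ be the local system with stalk $\kk[t]/(t-1)^n$ on which this generator acts by $t$. Choose an isomorphism $T\simeq\Gm^r$. For a rank one local system $\chi$ on $T$, the \emph{free tower at $\chi$} is
\[
\cL_n=\chi\otimes(\cJ_n\boxtimes\dots\boxtimes\cJ_n),
\]
as in \cite{BY}. Unipotent local systems on $T$ are finite length modules over a power series ring in $r$ variables, and $\cJ_\bullet^{\boxtimes r}$ represents the free module of rank one. So $\cL_\bullet$ is independent of the coordinates, up to pro-isomorphism. An isogeny of tori induces a finite, hence free, extension of these rings. Therefore, for linearly independent characters $f_1,\dots,f_r$ of $T$, there is a pro-isomorphism
\begin{equation}\label{eq:isogeny}
\chi\otimes f_1^*\cJ_\bullet\otimes\dots\otimes f_r^*\cJ_\bullet\simeq\cL_\bullet^{\oplus c}\qquad\text{for some }c\ge1.
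\end{equation}

\begin{lemma}\label{lem:nakayama}
Let $\Phi\colon D(T)\to D(X)$ be triangulated. Then $\Phi(\chi)=0$ if and only if all the systems $H^i\Phi(\cL_\bullet)$ are null.
\end{lemma}
\begin{proof}
Both $\cL_n$ and the kernel of $\cL_n\to\cL_1=\chi$ are iterated extensions of $\chi$. This gives one direction. It also shows that if $i$ is the top degree of $\Phi(\chi)\ne0$, then $H^i\Phi(\cL_n)\to H^i\Phi(\chi)$ is onto for all $n$.
\end{proof}

\subsection{Radon transforms.}\label{ss:radon}
Let $B_1,B_2$ be Borel subgroups containing $T$, with unipotent radicals $U_1,U_2$, and let $U_1^-$ be opposite to $U_1$. For a right $U_1$-equivariant complex $\cG$ on $X\times G$, its Radon transforms \emph{to $B_2$} are
\[
R_?\cG(z,x)=\int^?_{u\in U_2\cap U_1^-}\cG(z,xu)[\dim U_2\cap U_1^-],\qquad ?\in\{!,*\}.
\]
They are right $U_2$-equivariant. Left Radon transforms are defined in the same way.

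A complex is \emph{monodromic} if it lies in the triangulated category generated by the complexes satisfying $\cG(z,xt)\simeq\cG(z,x)\otimes\chi(t)$ for some rank one $\chi$. We use the following standard fact.
\begin{quote}
On monodromic complexes, $R_*$ from $B_1$ to $B_2$ and $R_!$ from $B_2$ to $B_1$ are mutually inverse.
\end{quote}
It reduces to adjacent Borel subgroups. There it says that the standard and costandard kernels of a simple reflection are mutually inverse; see \cite{BB}, \cite[\S3]{LY} and \cite[\S2.3]{GIT}.

The functor $R_!$ commutes with $*$-pullback in $X$, and $R_*$ commutes with $*$-pushforward in $X$. Hence, on monodromic complexes, \emph{both transforms commute with both operations}.

\subsection{Kernels.}
Fix a variety $S$ of parameters. The functors of Subsection \ref{ss:intro} make sense after multiplying all spaces by $S$. For a local system $\cL$ on $T$ put
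\[
\Mel_\cL=R_!\circ M_\cL\circ\hc_*\colon D(G\times S)\to D(Y^-\times S).
\]
For $\F\in D(G\times S)$ and $\cK\in D(G)$, define a complex on $G^3\times S$ by
\[
\langle\F,\cK\rangle(g,x,y,s)=\F(g,s)\otimes\cK(x^{-1}gy)[\dim G].
\]
It becomes an external product if $x^{-1}gy$ is used as a coordinate in place of $x$ or of $y$. So it is perverse when $\F$ and $\cK$ are. Also, its Radon transforms in $x$ and in $y$ are obtained by applying the left and the right Radon transform to $\cK$.

Let $\Delta(\cL)$ be the extension by zero to $G$ of the pullback of $\cL[\dim G]$ along $U^-TU\to T$. It is perverse, because the open cell is affine.

\begin{lemma}\label{lem:kernel}
The normalized pullback of $\Mel_\cL(\F)$ to $G\times G\times S$ is $\int^*_{g\in G}\langle\F,\Delta(\cL)\rangle$, functorially in $\cL$.
\end{lemma}
\begin{proof}
The normalized pullback of $M_\cL\hc_*\F$ is
\[
\int^*_{b\in B}\F(xby^{-1},s)\otimes\cL(b)[\dim B+\dim G]=\int^*_{g\in G}\langle\F,\cK\rangle,
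\]
where $\cK$ is the pullback of $\cL[\dim B]$ to $B$. The left transform $R_!$ takes $\cK$ to $\Delta(\cL)$. It commutes with $\int^*_g$ by Subsection \ref{ss:radon}.
\end{proof}

\subsection{Main results.}

\begin{theorem}\label{thm:main}
Let $\F$ be a perverse sheaf on $G\times S$, and let $\cL_\bullet$ be a free tower. Then the tower $\Mel_{\cL_\bullet}(\F)$ is perverse.
\end{theorem}

\begin{proposition}\label{prop:conservative}
If $\F\in D(G\times S)$ and $\Mel_\chi(\F)=0$ for all rank one $\chi$, then $\F=0$.
\end{proposition}

\begin{corollary}\label{cor:monodromic}
If $\F$ is perverse and $\hc_*\F$ is monodromic, then $R_!\hc_*\F$ is perverse.
\end{corollary}

It is well known that the Harish-Chandra transform of a character sheaf is monodromic \cite{MV}. So Corollary \ref{cor:monodromic} contains the t-exactness in the main theorem of \cite{GIT}.

\begin{corollary}\label{cor:universal}
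In setting \textup{(B)} the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The functor $\Mel\colon D(G\times S)\to D(Y^-\times S,\Lambda)$ is t-exact and conservative.
\item If $\F$ is perverse and $i\ge1$, then $\Mel_\chi(\F)$ lies in degrees $(-i,0]$ for all $\chi$ outside a closed subset of $T^\vee$ of codimension at least $i$.
\end{enumerate}
\end{corollary}

The next section collects the three ingredients of the proof of Theorem \ref{thm:main}.

\section{Restriction to the boundary}

\subsection{The local Mellin transform.}
For one function, the following lemma is part of Beilinson's construction of nearby cycles \cite{Bei2}. For several functions it is a form of the local Gabber--Loeser theorem; compare \cite{Sab,LMW2}.

\begin{lemma}\label{lem:local}
Let $f_1,\dots,f_m$ be regular functions on $X$ with common zero set $X_0$. Let $j\colon X^\circ\to X$ be the open set where all of them are invertible. For $\cG\in D^{\ge0}(X^\circ)$ we have
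\[
j_*(\cG\otimes f_1^*\cJ_\bullet\otimes\dots\otimes f_m^*\cJ_\bullet)|_{X_0}\ge0 .
\]
\end{lemma}
\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Let $X'$ be the common zero set of $f_1,\dots,f_{m-1}$, and put
\[
\cQ_{n,n'}=j_*(\cG\otimes f_1^*\cJ_n\otimes\dots\otimes f_{m-1}^*\cJ_n\otimes f_m^*\cJ_{n'})|_{X'} .
\]
For fixed $n'$, apply the induction hypothesis to the $*$-extension of $\cG\otimes f_m^*\cJ_{n'}$ to the set $\{f_1\cdots f_{m-1}\ne0\}$. It gives $\cQ_{\bullet,n'}\ge0$. Hence the diagonal tower $\cQ_n=\cQ_{n,n}$ is $\ge0$.

Let $u$ be the affine open embedding of $\{f_m\ne0\}$ into $X'$. Consider the triangle
\[
u_!u^*\cQ_n\to\cQ_n\to\cQ_n|_{X_0} .
\]
Since $u_!u^*$ is t-exact, it suffices to show that the kernels of $u_!u^*H^0\cQ_n\to H^0\cQ_n$ form a null system. For a perverse sheaf $\cA$ on $\{f_m\ne0\}$ put
\[
\kappa_n(\cA)=\ker\bigl(u_!(\cA\otimes f_m^*\cJ_n)\to u_*(\cA\otimes f_m^*\cJ_n)\bigr).
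\]
We have $u^*H^0\cQ_{n,n'}=\cA_n\otimes f_m^*\cJ_{n'}$ for a system $\cA_\bullet$ of perverse sheaves. So the kernel in question is contained in $\kappa_n(\cA_n)$, and it is enough to prove that $\kappa_\bullet(\cA)$ is null for each fixed $\cA$.

Let $\Psi$ be the unipotent nearby cycles of $\cA$, with monodromy $\tau$, and let $(\tau-1)^e=0$. Then $\kappa_n(\cA)$ is the kernel of $\tau t-1$ on $\Psi\otimes\kk[t]/(t-1)^n$. On this kernel $t=\tau^{-1}$, so it is killed by $(t-1)^e$. It therefore lies in the image of $(t-1)^{n-e}$ and maps to zero at level $n-e$.
\end{proof}

\subsection{Restriction to a parabolic orbit.}
Let $Q=LV$ and $Q^-=LV^-$ be opposite parabolic subgroups with common Levi subgroup $L\supset T$. For a Borel subgroup $B_1\supset T$ put $B_1'=(B_1\cap L)V^-$. The product decompositions
\[
QB_1=V\cdot L\cdot(U_1\cap V^-),\qquad QB_1'=V\cdot L\cdot V^-
\]
define projections of both sets to $L$. The second set is open in $G$.

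\begin{lemma}\label{lem:move}
Let $\cG\in D(X\times G)$ be left $V$-equivariant, right $U_1$-equivariant and monodromic. Let $\cG'=R_*\cG$ be its transform to $B_1'$. Then $\cG|_{X\times QB_1}$ and $\cG'|_{X\times QB_1'}$ are normalized pullbacks of the same complex on $X\times L$, functorially in $\cG$.
\end{lemma}
\begin{proof}
By equivariance, both restrictions are pulled back from $X\times L$. Put $d=\dim U_1\cap V$. Since $\cG=R_!\cG'$, and since $\cG'$ is left $V$-equivariant, for $l\in L$ we get
\[
\cG(z,l)=\int^!_{u\in U_1\cap V}\cG'(z,lu)[d]=\cG'(z,l)[-d].
\]
The codimension of $QB_1$ in $G$ is $d$, so the normalizations agree.
\end{proof}

\subsection{Toroidal compactifications.}\label{ss:toroidal}
Fix a smooth complete toroidal $G\times G$-equivariant embedding $j\colon G\to\overline G$. It exists in every characteristic and has the following structure \cite[\S\S6.1--6.2]{BK}.

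The multiplication $U^-\times T\times U\to G$ extends to an open embedding $U^-\times\overline T\times U\to\overline G$. Here $\overline T$ is a smooth toric variety on which the negative roots are regular functions. Every $G\times G$-orbit $Z\subset\overline G$ meets $\overline T$ in exactly one $T$-orbit $O$.

Let $\nu_1,\dots,\nu_m$ be the cocharacters that generate the cone of $O$. Let $\overline T_O\simeq\mathbb A^m\times\Gm^{r-m}$ be the affine chart in which $O$ is the closed orbit. Let $L$ be the centralizer of $\nu_1,\dots,\nu_m$, and let $P=LV\supset B$ and $P^-=LV^-\supset B^-$ be the corresponding parabolic subgroups. The roots of $V^-$ vanish on $O$. There is an equivariant map
\[
\varpi\colon Z\to G/P\times G/P^-,\qquad \varpi(azb^{-1})=(aP,bP^-)\quad\text{for }z\in O .
\]
Its fiber is a quotient of $L$ by a central subgroup, so $\varpi$ is affine.

The $\nu_a$ are linearly independent and central in $L$. Hence there are characters $f_1,\dots,f_m$ of $L$ with
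\begin{equation}\label{eq:characters}
\langle f_a,\nu_a\rangle>0,\qquad\langle f_a,\nu_b\rangle=0\quad\text{for }a\ne b.
\end{equation}
Each $f_a$ is regular on $\overline T_O$, and its zero set is the $a$-th boundary divisor.

\section{Proof of the main results}

\subsection{Reduction to a stratum.}
For an orbit $Z$ as above and a $B^-\times B$-orbit $\Omega\subset G/P\times G/P^-$, put
\[
\Sigma=\{(z,x,y,s)\in Z\times G\times G\times S:\ \varpi(x^{-1}zy)\in\Omega\}.
\]
These finitely many \emph{strata} partition $\overline G\times G\times G\times S$. They can be ordered so that all initial unions are open. The substitution $z\mapsto x^{-1}zy$ identifies $\Sigma$ with $\varpi^{-1}(\Omega)\times G\times G\times S$. Since $\Omega$ is an affine space and $\varpi$ is affine, the projection $\pi_\Sigma\colon\Sigma\to G\times G\times S$ is affine.

\begin{proposition}\label{prop:stratum}
Let $\F$ be perverse, let $\cL_\bullet$ be free, and put $\cP_n=j_*\langle\F,\Delta(\cL_n)\rangle$. Then $\cP_\bullet|_\Sigma\ge0$ for every stratum $\Sigma$.
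\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:kernel} we must study the pushforward of the perverse sheaf $\langle\F,\Delta(\cL_n)\rangle$ along the affine variety $G$. It lies in $D^{\le0}$ by Artin vanishing.

It is also the pushforward of $\cP_n$ along the complete variety $\overline G$. So it has a finite filtration, functorial in $n$, with graded pieces $\pi_{\Sigma!}(\cP_n|_\Sigma)$. Each $\pi_{\Sigma!}$ is left t-exact, again by Artin vanishing. Proposition \ref{prop:stratum} shows that the tower is $\ge0$.
\end{proof}

\subsection{Proof for a stratum.}
We now prove Proposition \ref{prop:stratum}.

\emph{Step 1: passing to a chart.}
The claim is local on $Z$. The action $(g,x,y)\mapsto(agb^{-1},ax,by)$ of $G\times G$ preserves $x^{-1}gy$ and $\Sigma$, and only translates $\F$. Finitely many translates of $U^-\times\overline T_O\times U$ cover $Z$, so we may work over this open set.

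Write $g=u^-tu$, and substitute $u^-x$ for $x$ and $u^{-1}y$ for $y$. This turns $x^{-1}gy$ into $x^{-1}ty$. We absorb $U^-\times U$ into $S$, so that $\F$ is now a perverse sheaf on $T\times S$. For $\cK\in D(G)$, let $\cP(\cK)$ be the $*$-extension of
\[
\F(t,s)\otimes\cK(x^{-1}ty)[\dim G]
\]
to $\overline T_O\times G\times G\times S$. Let $\cP_O(\cK)$ be its restriction to $O\times G\times G\times S$.

In these coordinates $\Sigma=O\times Pw_1B^-\times P^-w_2B\times S$ for some $w_1,w_2\in N_G(T)$. Substitute $xw_1$ for $x$ and $yw_2$ for $y$, and put
\[
B_1=w_1B^-w_1^{-1},\qquad B_2=w_2Bw_2^{-1},\qquad w=w_1w_2^{-1}.
\]
The kernel becomes the perverse sheaf $\cK_n$ obtained by pulling back a free tower on $Tw$ to the open cell $U_1\cdot Tw\cdot U_2$, shifting, and extending by zero. We must prove that
\begin{equation}\label{eq:goal}
\cP_O(\cK_\bullet)|_{O\times PB_1\times P^-B_2\times S}\ge0 .
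\end{equation}

\emph{Step 2: equivariance on the boundary.}
For a root $\alpha$ of $V$, let $u_{\pm\alpha}\colon\Ga\to G$ be root homomorphisms. Consider the two actions of $c\in\Ga$ that fix $t$ and send $(x,y)$ to
\begin{equation}\label{eq:actions}
\bigl(u_\alpha(c)x,\ u_\alpha(\alpha(t)^{-1}c)y\bigr)\qquad\text{and}\qquad
\bigl(u_{-\alpha}(\alpha(t)^{-1}c)x,\ u_{-\alpha}(c)y\bigr).
\end{equation}
Both preserve $x^{-1}ty$ and extend over $\overline T_O$. So $\cP(\cK)$ is equivariant for them, whatever $\cK$ is. The function $\alpha(t)^{-1}$ vanishes on $O$. Hence $\cP_O(\cK)$ is left equivariant for the root subgroups of $V$ in the variable $x$, and for those of $V^-$ in the variable $y$. Equivariance under a connected unipotent group can be checked on generating subgroups. So $\cP_O(\cK)$ is left $V\times V^-$-equivariant.

\emph{Step 3: moving to the open orbit.}
Put $B_1'=(B_1\cap L)V^-$ and $B_2'=(B_2\cap L)V$. Let $\cK_n'$ be the left transform $R_*$ of $\cK_n$ to $B_1'$. Let $\cK_n''$ be the right transform $R_*$ of $\cK_n'$ to $B_2'$.

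By Subsection \ref{ss:radon}, $\cP_O$ takes these transforms to the Radon transforms in $x$ and in $y$. Step 2 lets us apply Lemma \ref{lem:move}, first in $x$ with $Q=P$ and then in $y$ with $Q=P^-$. It shows that \eqref{eq:goal} is equivalent to
\begin{equation}\label{eq:goal2}
\cP_O(\cK''_\bullet)|_{O\times VP^-\times V^-P\times S}\ge0 .
\end{equation}

\emph{Step 4: the new kernel.}
The groups $U_1$ and $wU_2w^{-1}$ are opposite. So $B_1'wB_2=(U_1\cap U_1')\cdot Tw\cdot U_2$, and multiplication is an isomorphism
\[
(U_1\cap U_1'^{\,-})\times B_1'wB_2\xrightarrow{\ \sim\ }B_1wB_2 .
\]
Consider the perverse sheaf obtained from our local system on $Tw$ by pulling back to $B_1'wB_2$, shifting, and extending by zero. The isomorphism shows that its left transform $R_!$ to $B_1$ is $\cK_n$. So this perverse sheaf is $\cK_n'$. This is where we use that $\cK_n$ is extended by zero from the \emph{open} cell.

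The sheaf $\cK_n'$ is left $V^-$-equivariant. Lemma \ref{lem:move} with $Q=P^-$ therefore computes $\cK_n''|_{V^-LV}$ from $\cK_n'|_{P^-B_2}$. If $w\notin L$, the cell $B_1'wB_2$ is disjoint from $P^-B_2$, and $\cK_n''|_{V^-LV}=0$. If $w\in L$, that cell is the preimage in $P^-B_2$ of the Bruhat cell
\[
C=(B_1\cap L)\,w\,(B_2\cap L)\subset L .
\]
In that case $\cK_n''|_{V^-LV}$ is perverse. It is the shifted extension by zero from $V^-CV$ of the pullback of the local system on $Tw$.

Regard the characters $f_1,\dots,f_m$ of \eqref{eq:characters} as functions on $V^-LV$. On $V^-CV$ they factor through $Tw$. Complete their restrictions to $T$ to $r$ linearly independent characters and apply \eqref{eq:isogeny}. In both cases we obtain a pro-isomorphism
\begin{equation}\label{eq:shape}
(\cK''_\bullet|_{V^-LV})^{\oplus c}\simeq\cA_\bullet\otimes f_1^*\cJ_\bullet\otimes\dots\otimes f_m^*\cJ_\bullet ,
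\end{equation}
where each $\cA_n$ is a perverse sheaf on $V^-LV$.

\emph{Step 5: conclusion.}
Write $V$ and $V^-$ as ordered products of root subgroups. Apply the corresponding actions \eqref{eq:actions} in turn to points of $\overline T_O\times P^-\times P$. This gives a map
\[
e\colon\overline T_O\times V\times V^-\times P^-\times P\to\overline T_O\times G\times G
\]
of smooth schemes over $\overline T_O$. Over $O$ it is the open embedding $(v,v^-,x,y)\mapsto(vx,v^-y)$, with image $O\times VP^-\times V^-P$. So $e$ is \'etale on a neighborhood $E$ of the part over $O$, and we may check \eqref{eq:goal2} on $E\times S$.

The actions preserve $x^{-1}ty$. Hence over $T$ the kernel pulls back to $\cK_n''(x^{-1}ty)$, where now $x\in P^-$ and $y\in P$. In particular $x^{-1}ty\in V^-LV$. The function
\[
\tilde f_a=f_a(x^{-1}ty)=f_a(x)^{-1}f_a(t)f_a(y)
\]
extends to $E$, and its zero set is the preimage of the $a$-th boundary divisor of $\overline T_O$. By \eqref{eq:shape}, it suffices to prove that the diagonal of the double system
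\[
j_*(\cG_{n'}\otimes\tilde f_1^*\cJ_n\otimes\dots\otimes\tilde f_m^*\cJ_n)\big|_{\tilde f_1=\dots=\tilde f_m=0},
\qquad \cG_{n'}=\F(t,s)\otimes\cA_{n'}(x^{-1}ty)[\dim G],
\]
is $\ge0$. Here $j$ is the inclusion of the part of $E\times S$ over $T$. Each $\cG_{n'}$ is the pullback along $e$ of an external product of perverse sheaves, so it is perverse. For fixed $n'$, Lemma \ref{lem:local} shows that the tower in $n$ is $\ge0$. Hence so is the diagonal. \qed

\subsection{Conservativity.}
For a $T$-torsor $X\to X/T$, define $M_\cL$ on $D(X)$ as in Subsection \ref{ss:intro}. The next lemma is essentially contained in \cite{GL}.

\begin{lemma}\label{lem:torus}
Let $\cG\in D(X)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $M_\chi\cG=0$ for all rank one $\chi$, then $\cG=0$.
\item If $M_{\cL_\bullet}\cG$ is perverse for all free towers, then $\cG$ is perverse.
\end{enumerate}
\end{lemma}
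\begin{proof}
Apply Theorem \ref{thm:main} with $G=T$, locally on $X/T$. Modulo null systems, the functor $H^0M_{\cL_\bullet}$ is exact on perverse sheaves, and $H^iM_{\cL_\bullet}\cG=H^0M_{\cL_\bullet}H^i\cG$. If this last system is null, Lemma \ref{lem:nakayama} shows that $M_\chi$ kills every subquotient of $H^i\cG$. So (b) follows from (a).

The functor $M_\chi$ is a composition of $r$ such functors for $\Gm$. Taking $!$-fibers, we reduce (a) to $X=T=\Gm$. By the first paragraph we may assume that $\cG$ is simple perverse. Its Euler characteristic is zero. By the Grothendieck--Ogg--Shafarevich formula it is a shifted tame local system, hence of the form $\chi^{-1}[1]$. Then $M_\chi\cG\ne0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:conservative}]
Subsection \ref{ss:radon} and Lemma \ref{lem:torus}(a) give $\hc_*\F=0$. We now use the Springer sheaf, following \cite{MV}. Up to shift, $p_*q^*\hc_*\F$ is the $*$-convolution $\F*\mathrm{Spr}$. Here $\mathrm{Spr}$ is the pushforward of $\kk[2N]$ along the semismall map $G\times^BU\to G$. So $\F*\mathrm{Spr}=0$.

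The top cohomology of the fiber $G/B$ over $1$ gives a surjection $\mathrm{Spr}\to\delta_1$ of perverse sheaves. By Artin vanishing, $*$-convolution is right t-exact in each variable. So if $\F\ne0$ has top degree $i$, then $H^i(\F*\mathrm{Spr})$ maps onto $H^i\F$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:monodromic}]
The functor $M_\cL$ commutes with $R_*$, hence with $R_!$ on monodromic complexes. So $M_{\cL_\bullet}R_!\hc_*\F=\Mel_{\cL_\bullet}(\F)$ is perverse, and Lemma \ref{lem:torus}(b) applies.
\end{proof}

\subsection{From towers to the universal local system.}
We prove Corollary \ref{cor:universal}. Let $\F$ be perverse and put $\cM=\Mel(\F)$. Let $t_1,\dots,t_r$ be a basis of $\pi_1(T)$. For $\chi\in T^\vee$, let $I_n\subset\Lambda$ be the ideal generated by the $(t_a-\chi(t_a))^n$. Since $\Lambda/I_n$ has a Koszul resolution,
\[
\cM\otimes^L_\Lambda\Lambda/I_n=\Mel_{\cL_n}(\F).
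\]
This formula holds for any complex $\F$, so Proposition \ref{prop:conservative} gives conservativity.

Perverse sheaves with coefficients in $\Lambda$ form a noetherian category \cite{Ach}. So for such a sheaf $\cA$ and $\lambda\in\Lambda$, the kernels of $\lambda^n$ on $\cA$ stabilize. With transition maps $\lambda$, they form a null system. By induction on the number of generators, $H^i(\cA\otimes^L\Lambda/I_\bullet)$ is null for $i<0$. Therefore, modulo null systems,
\[
H^i(\cM\otimes^L_\Lambda\Lambda/I_\bullet)\simeq H^i\cM/I_\bullet H^i\cM .
\]
For $i\ne0$ the left side is null by Theorem \ref{thm:main}. The right side has surjective transition maps, so it vanishes. This holds for every $\chi$. If $H^i\cM$ were nonzero, it would be a nonzero shifted local system of finitely generated modules on an open subset of its support. That contradicts Nakayama's lemma, and (a) follows.

For (b), choose a stratification by smooth connected strata on which the $!$-restrictions of $\cM$ have locally constant cohomology. On a stratum of dimension $d$, the stalk $C$ of this restriction lies in degrees $\ge-d$. Since $\Lambda$ is regular, the finitely many cohomology modules of these complexes $C$ have projective dimension $<i$ outside a closed set of codimension $\ge i$. For $\chi$ outside this set, $C\otimes^L_\Lambda\Lambda/I_1$ lies in degrees $>-d-i$. So $\Mel_\chi(\F)\in D^{>-i}$. The upper bound was shown in the proof of Theorem \ref{thm:main}. \qed

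\section{Applications}

\subsection{The Kazhdan--Laumon Fourier transform.}
Work in setting (E), in positive characteristic, and fix a nontrivial Artin--Schreier sheaf $\cL_\psi$. For a simple root $\alpha$, let $\varphi_\alpha\colon\mathrm{SL}_2\to G$ be the root homomorphism. Let $U_0\subset\mathrm{SL}_2$ be the upper unitriangular subgroup, and let $c(h)$ be the lower left entry of $h$. On $D(G/U\times X)$, suppressing the second variable, put
\[
\Four_{\alpha,?}\,\cG(x)=\int^?_{h\in\mathrm{SL}_2/U_0}\cG(x\varphi_\alpha(h))\otimes\cL_\psi(c(h))[2],\qquad?\in\{!,*\}.
\]
Let $\Four_?$ be the composition of these functors along a reduced word for the longest element of $W$ \cite{KL}. We apply it in the first variable, after normalized pullback from $Y$ to $G/U\times G/U$.

\begin{theorem}\label{thm:fourier}
The functors $\Four_*\circ\hc_*$ and $\Four_!\circ\hc_!$ are t-exact and conservative on $D(G\times S)$.
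\end{theorem}

Let $s$ be the reflection in $\alpha$ and $\dot s=\varphi_\alpha\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Put $R_\alpha\cG(x)=\int^!_{u\in U_0}\cG(x\varphi_\alpha(u)\dot s)[1]$. Up to translation by $\dot s$, this is $R_!$ for two adjacent Borel subgroups.

\begin{lemma}\label{lem:fourier}
For a free tower $\cL_\bullet$ there are isomorphisms $M_{\cL_n}\circ\Four_{\alpha,*}\simeq R_\alpha\circ M_{s^*\cL_n}$, compatible in $n$.
\end{lemma}
\begin{proof}
Let $P_\alpha$ be the minimal parabolic subgroup attached to $\alpha$. The left side is
\[
\cG\mapsto\int^*_{h\in P_\alpha/U}\cG(xh)\otimes\cK_n(h),
\]
where $\cK_n$ is the $*$-pushforward of $\cL_n\boxtimes c^*\cL_\psi[r+2]$ along the $\Gm$-torsor
\[
T\times\mathrm{SL}_2/U_0\to P_\alpha/U,\qquad(t,h)\mapsto t\varphi_\alpha(h).
\]
The pullback of $\cK_n$ to this torsor is
\[
\int^*_{z\in\Gm}\cL_n(t\alpha^\vee(z))\otimes\cL_\psi(z\,c(h))[r+2].
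\]
This is a smooth pullback of a Fourier--Deligne transform in the variable $z$. It can therefore be computed as $\int^!_{z\in\mathbb A^1}$ of the $*$-extension across $z=0$. The $*$-extension to $\mathbb A^1$ of a tame local system on $\Gm$ has no compactly supported cohomology. So the integral vanishes where $c(h)=0$, and $\cK_n$ is extended by zero from $B\dot sB/U$.

The complex $\cK_n$ is left $U$-equivariant, so it is determined by its restriction to $T\dot s$. Now $\cL_n$ is a multiplicative local system of free rank one modules over the local ring $\Lambda_n=(\kk[t]/(t-1)^n)^{\otimes r}$. So that restriction is
\[
\cL_n\otimes_{\Lambda_n}\Gamma_n[r+1],\qquad\Gamma_n=R\Gamma(\Gm,\alpha^{\vee*}\cL_n\otimes\cL_\psi)[1].
\]
For a tame local system $\mathcal E$ on $\Gm$, the complex $R\Gamma(\Gm,\mathcal E\otimes\cL_\psi)[1]$ is a vector space of dimension $\operatorname{rk}\mathcal E$, and it is exact in $\mathcal E$. Hence $\Gamma_n$ is a cyclic $\Lambda_n$-module of dimension $\dim\Lambda_n$, and the transition maps are onto. Compatible generators identify $\Gamma_\bullet$ with $\Lambda_\bullet$.

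Thus $\cK_n$ is the extension by zero of the pullback of $\cL_n[r+1]$ to $B\dot sB/U$. On monodromic complexes the inverse of $R_\alpha$ is a $*$-integral, so it may be applied to the kernel. It takes $\cK_n$ to the kernel of $M_{s^*\cL_n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fourier}]
Up to translation by a representative of the longest element $w_0$, the composition of the $R_\alpha$ along a reduced word is $R_!$. So by Lemma \ref{lem:fourier}, the tower $M_{\cL_\bullet}\Four_*\hc_*\F$ is a translate of the normalized pullback of $\Mel_{w_0^*\cL_\bullet}(\F)$. Theorem \ref{thm:main} and Lemma \ref{lem:torus}(b) give t-exactness. Proposition \ref{prop:conservative} gives conservativity. The $!$-version follows by Verdier duality, with $\psi^{-1}$ in place of $\psi$.
\end{proof}

\subsection{Spherical varieties.}\label{ss:spherical}
Let $H\subset G$ be a closed subgroup such that $BH$ is dense in $G$. The horospherical transform of the spherical variety $G/H$ is
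\[
\mathfrak h_*\colon D(G/H)\to D(G/U),\qquad\mathfrak h_*\F(x)=\int^*_{u\in U}\F(xuH)[\dim H].
\]

\begin{corollary}\label{cor:spherical}
If $\F$ is a perverse sheaf on $G/H$ and $\cL_\bullet$ is a free tower, then the tower $R_!M_{\cL_\bullet}\mathfrak h_*\F$ on $G/U^-$ is perverse. In positive characteristic, $\Four_*\circ\mathfrak h_*$ is t-exact.
\end{corollary}
\begin{proof}
Let $\widetilde\F$ be the normalized pullback of $\F$ to $G$. The map $G/U\times H\to Y$, $(x,h)\mapsto(xU,hU)$, is a base change of $H\to G/B$. The latter is the orbit map of an open orbit, so it is smooth up to a universal homeomorphism. The normalized pullback of $\hc_*\widetilde\F$ to $G/U\times H$ is therefore $\mathfrak h_*\F\boxtimes\kk[\dim H]$. This pullback is t-exact and commutes with $M_\cL$, $R_!$ and $\Four_*$. Now apply Theorems \ref{thm:main} and \ref{thm:fourier}.
\end{proof}

\begin{remark}\label{rem:failure}
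The Mellin transform cannot be omitted. Take $H=U^-$ and let $\F$ be the skyscraper at the base point. Then $R_!\mathfrak h_*\F$ is the $!$-pushforward of $\kk[2N]$ along $U^-U\to G/U^-$. If $N>r$, for instance if $G=\mathrm{SL}_3$, the general nonempty fiber has dimension $e>0$, and $H^e$ of the pushforward is nonzero. By the proof above, $R_!\hc_*$ does not take the perverse sheaf $\kk_{U^-}[N]$ to a perverse sheaf.
\end{remark}

\subsection{Supports.}
We return to setting (B). For $\F\in D(G\times S)$, let $\Sp(\F)\subset T^\vee$ be the support of $\Mel(\F)$ over $\Lambda$. By Nakayama's lemma and Subsection \ref{ss:radon},
\[
\Sp(\F)=\{\chi:\ M_\chi\hc_*\F\ne0\}.
\]
By Corollary \ref{cor:universal}, this closed set is nonempty for $\F\ne0$, and it is the union of the sets $\Sp(\F')$ over the simple constituents $\F'$ of all $H^i\F$.

For a subtorus $A\subset T$ and a rank one local system $\eta$ on $A$, put
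\[
T^\vee_{A,\eta}=\{\chi:\ \chi|_A\simeq\eta\}.
\]
These are the translated subtori of $T^\vee$. We say that $\cG\in D(Y\times S)$ has \emph{type $(A,\eta)$} if $\cG(xa,y)\simeq\cG(x,y)\otimes\eta^{-1}(a)$ for $a\in A$. Let $\ch=p_*q^*[N]$ be the left adjoint of $\hc_*$.

\begin{theorem}\label{thm:support}
Let $\F$ be a simple perverse sheaf on $G\times S$. There is a pair $(A,\eta)$, unique up to $W$, such that $\Sp(\F)=W\cdot T^\vee_{A,\eta}$. Moreover, $\F$ is a quotient of $H^0\ch(\cG)$ for a complex $\cG$ of type $(A,\eta)$.
\end{theorem}

\begin{lemma}\label{lem:Wstable}
The set $\Sp(\F)$ is $W$-stable for every $\F$. If $\cG$ has type $(A,\eta)$, then $\Sp(\ch\,\cG)\subset W\cdot T^\vee_{A,\eta}$.
\end{lemma}
\begin{proof}
For a Borel subgroup $B_1\supset T$, let $\chi_{B_1}$ be the pullback of $\chi$ to $B_1$. By the proof of Lemma \ref{lem:kernel}, $\chi\notin\Sp(\F)$ means that $\int^*_g\langle\F,\chi_B\rangle=0$. The left transform $R_!$ of $\chi_B$ to $B_1$ equals the right transform $R_!$ of $\chi_{B_1}$ to $B$. So the vanishing does not depend on the Borel subgroup. Conjugating the kernel by $N_G(T)$ gives the first claim.

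For the second claim we omit $S$ from the notation. Up to shift, the $!$-stalk of $M_\chi\hc_*\ch\,\cG$ at $(x,y)$ is the cohomology of $B\times G/B$ with coefficients in
\[
(b,zB)\mapsto\cG(xby^{-1}z,z)\otimes\chi(b),
\]
where $\cG$ is $!$-pulled back. Take the $!$-fiber over $zB$, and choose $z$ so that $y^{-1}z=uw$ with $u\in U$ and $w\in N_G(T)$. After the substitution $b\mapsto bu^{-1}$ we get the complex $\cG(xbw,z)\otimes\chi(b)$ on $B$. Under right multiplication by $waw^{-1}$, with $a\in A$, it transforms by $\eta^{-1}(a)\otimes\chi(waw^{-1})$. If $\chi\notin W\cdot T^\vee_{A,\eta}$, this local system on $A$ is nontrivial. Then the cohomology of every fiber vanishes.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $\F$ be simple perverse, and suppose that $T^\vee_{A,\eta}$ contains an irreducible component of $\Sp(\F)$. Then $\F$ is a quotient of $H^0\ch(\cG)$ for a complex $\cG$ of type $(A,\eta)$.
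\end{lemma}
\begin{proof}
Let $I$, $\mathfrak p$ and $\mathfrak q$ be the ideals of $T^\vee_{A,\eta}$, of the given component, and of the union of the other components. The perverse sheaf $\cM=\Mel(\F)$ is killed by $\mathfrak p^e\mathfrak q^e$ for some $e$, but not by $\mathfrak q^e$. Since $I\subset\mathfrak p$, it has a nonzero subobject killed by $I$. So the natural map
\begin{equation}\label{eq:torsion}
\RHom_\Lambda(\Lambda/I,\cM)\to\cM
\end{equation}
is nonzero on $H^0$.

Put $\cG(x,y)=\int^*_{a\in A}\hc_*\F(xa,y)\otimes\eta(a)$. It has type $(A,\eta)$, and restriction to $a=1$ gives a map $\cG\to\hc_*\F$. Computing the cohomology of $A$ by a Koszul complex, we find
\[
\int^*_{a\in A}\cL_\Lambda(ta^{-1})\otimes\eta(a)=\RHom_\Lambda(\Lambda/I,\cL_\Lambda)(t).
\]
Hence $R_!M_{\cL_\Lambda}$ takes the map $\cG\to\hc_*\F$ to \eqref{eq:torsion}.

By adjunction, that map factors through $\hc_*$ of a map $\ch\,\cG\to\F$. So $H^0\Mel(\ch\,\cG)\to\cM$ is nonzero. Since $\Mel$ is t-exact, $H^0\ch(\cG)\to\F$ is nonzero, hence onto.
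\end{proof}

\begin{lemma}\label{lem:linear}
Each $\Sp(\F)$ is a finite union of translated subtori.
\end{lemma}
\begin{proof}
By constructibility, $\Sp(\F)$ is the union of the supports of finitely many $!$-stalks of $M_{\cL_\Lambda}\hc_*\F$. By base change, each of these supports is $\Sp(\cA)$ for a complex $\cA$ on the group $T$. So we may assume that $G=T$, that $S$ is a point, and that $\F$ is simple perverse. The rest follows \cite{GL}.

For $\chi$ outside finitely many translated subtori of codimension one, the map
\[
R\Gamma_c(T,\F\otimes\chi)\to R\Gamma(T,\F\otimes\chi)
\]
is an isomorphism. To see this, use d\'evissage and resolution of singularities to replace $\F$ by a proper direct image $f_*$ of a local system extended by zero. We may assume that the source of $f$ has a smooth compactification in which the complement of the domain of the local system has normal crossings. As $f$ is proper, it has a nonzero valuation $\nu\in\pi_1(T)$ along each divisor at infinity. It then suffices that $\chi(\nu)^{-1}$ is not an eigenvalue of the local monodromy around that divisor.

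For such $\chi$ the cohomology lies in degree $0$ by Artin vanishing. Its dimension is then the Euler characteristic of $\F$. So either $\Sp(\F)=T^\vee$, or $\Sp(\F)$ lies in the union of these translated subtori. In the second case Lemma \ref{lem:lift} applies with $\dim A=1$, and $\ch$ is the identity. So $\F$ is a rank one twist of the normalized pullback of a simple perverse sheaf on $T/A$. We conclude by induction on $\dim T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:support}]
By Lemma \ref{lem:linear}, an irreducible component of $\Sp(\F)$ has the form $T^\vee_{A,\eta}$. Lemma \ref{lem:lift} gives $\cG$. Lemma \ref{lem:Wstable} then gives
\[
W\cdot T^\vee_{A,\eta}\subset\Sp(\F)\subset\Sp(\ch\,\cG)\subset W\cdot T^\vee_{A,\eta}.
\]
Uniqueness holds because $T^\vee_{A,\eta}$ determines $(A,\eta)$.
\end{proof}

\begin{remark}\label{rem:equivariant}
Let $\F$ be a conjugation-equivariant simple perverse sheaf on $G$. Then the complex $\cG$ of Lemma \ref{lem:lift} is $G$-equivariant. Character sheaves, with monodromy not necessarily of finite order, are the simple constituents of the complexes $\ch\,\cG$ with $\cG$ equivariant of type $(T,\eta)$; see \cite{MV}. So $\F$ is a character sheaf exactly when $\Sp(\F)$ is finite.

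For any conjugation-equivariant perverse $\F$, the sheaf $\Mel(\F)$ is smooth along the $|W|$ Bruhat strata of $Y^-$. By \cite[\S\S6--7]{BYD}, its stalk on the open stratum is the Gabber--Loeser transform of the parabolic restriction of $\F$. The generic rank of this $\Lambda$-module is the Euler characteristic of $\F$.
\end{remark}

\begin{thebibliography}{LMW2}

\bibitem[Ach]{Ach} P.~Achar, \emph{Perverse sheaves and applications to representation theory}, Math. Surveys Monogr. 258, Amer. Math. Soc., 2021.

\bibitem[BB]{BB} A.~Beilinson and J.~Bernstein, A generalization of Casselman's submodule theorem, in \emph{Representation theory of reductive groups}, Progr. Math. 40, Birkh\"auser, 1983.

\bibitem[BBM]{BBM} R.~Bezrukavnikov, A.~Braverman and I.~Mirkovi\'c, Some results about geometric Whittaker model, \emph{Adv. Math.} 186 (2004).

\bibitem[Bei1]{Bei1} A.~Beilinson, On the derived category of perverse sheaves, in \emph{$K$-theory, arithmetic and geometry}, Lecture Notes in Math. 1289, Springer, 1987.

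\bibitem[Bei2]{Bei2} A.~Beilinson, How to glue perverse sheaves, in \emph{$K$-theory, arithmetic and geometry}, Lecture Notes in Math. 1289, Springer, 1987.

\bibitem[BFO]{BFO} R.~Bezrukavnikov, M.~Finkelberg and V.~Ostrik, Character $D$-modules via Drinfeld center of Harish-Chandra bimodules, \emph{Invent. Math.} 188 (2012).

\bibitem[BK]{BK} M.~Brion and S.~Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Progr. Math. 231, Birkh\"auser, 2005.

\bibitem[BY]{BY} R.~Bezrukavnikov and Z.~Yun, On Koszul duality for Kac--Moody groups, \emph{Represent. Theory} 17 (2013).

\bibitem[BYD]{BYD} R.~Bezrukavnikov and A.~Yom Din, On parabolic restriction of perverse sheaves, \emph{Publ. Res. Inst. Math. Sci.} 57 (2021); arXiv:1810.03297.

\bibitem[CYD]{CYD} T.-H.~Chen and A.~Yom Din, A formula for the geometric Jacquet functor and its character sheaf analogue, \emph{Geom. Funct. Anal.} 27 (2017).

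\bibitem[GIT]{GIT} R.~Gonin, A.~Ionov and K.~Tolmachov, On a t-exactness property of the Harish-Chandra transform, arXiv preprint, 2024.

\bibitem[GL]{GL} O.~Gabber and F.~Loeser, Faisceaux pervers $\ell$-adiques sur un tore, \emph{Duke Math. J.} 83 (1996).

\bibitem[GRV]{GRV} D.~Gaitsgory, N.~Rozenblyum and Y.~Varshavsky, Applications of (higher) categorical trace II: Deligne--Lusztig theory, arXiv:2603.26957.

\bibitem[KL]{KL} D.~Kazhdan and G.~Laumon, Gluing of perverse sheaves and discrete series representation, \emph{J. Geom. Phys.} 5 (1988).

\bibitem[LMW1]{LMW1} Y.~Liu, L.~Maxim and B.~Wang, Mellin transformation, propagation, and abelian duality spaces, arXiv:1709.02870.

\bibitem[LMW2]{LMW2} Y.~Liu, L.~Maxim and B.~Wang, Non-abelian Mellin transformations and applications, arXiv:2107.05608.

\bibitem[LY]{LY} G.~Lusztig and Z.~Yun, Endoscopy for Hecke categories, character sheaves and representations, \emph{Forum Math. Pi} 8 (2020).

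\bibitem[MV]{MV} I.~Mirkovi\'c and K.~Vilonen, Characteristic varieties of character sheaves, \emph{Invent. Math.} 93 (1988).

\bibitem[Sab]{Sab} C.~Sabbah, Modules d'Alexander et $\mathcal D$-modules, \emph{Duke Math. J.} 60 (1990).

\end{thebibliography}

\end{document}
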